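\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}

\title{A $0.64$-Approximation for\\ the Maximum Generalized Assignment Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the maximum generalized assignment problem, $n$ items are to be packed into $m$ capacitated bins so as to maximize total profit, where both the weight and the profit of an item depend on the bin that receives it. Since 2006, the best approximation guarantee for this problem has been $1-\frac1e+\delta\approx 0.632$, due to Feige and Vondr\'ak, with $\delta$ usually quoted as $10^{-180}$. Since 2008, the best inapproximability bound has been $\frac{10}{11}$, due to Chakrabarty and Goel.

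We improve both bounds. Our main result is a deterministic polynomial-time $0.64$-approximation, which rounds the configuration LP. Each bin is divided into slots that can be offered to two items, and a bipartite matching decides which items take the slots. The analysis rests on a new exchange property of knapsack constraints: up to a small total penalty, the items of every feasible set can be given distinct, lighter substitutes of similar value. We also show that the problem is NP-hard to approximate within any constant factor greater than $\frac{137}{153}\approx 0.8954$.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Many extensions of the knapsack problem are solved by reducing them to an assignment of items to several knapsacks. One example is the work of \citet{FSZ} on generalized incremental knapsack, where intervals of a growing capacity are treated as separate bins. In that application every item is small relative to its bin, and LP rounding loses almost nothing. In general, large and small items compete for the same bins, and the assignment problem is much less well understood. This paper is about the general case.

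\paragraph{Maximum generalized assignment.} An instance has $n$ items and $m$ bins, where bin $i$ has capacity $W_i$. Placing item $j$ in bin $i$ uses $w_{ij}>0$ units of capacity and earns a profit of $p_{ij}\ge 0$.\footnote{Zero weights are easy to remove. Make all data integral, multiply weights and capacities by $n+1$, replace zero weights by $1$, and add $n$ to each capacity.} A set of items $S$ is a \emph{configuration} of bin $i$ when $\sum_{j\in S}w_{ij}\le W_i$. The objective is to choose pairwise disjoint configurations $S_1,\dots,S_m$ that maximize $\sum_i\sum_{j\in S_i}p_{ij}$.

\paragraph{Directly-related work.} The rounding algorithm of \citet{ST} yields a $\frac12$-approximation, as noted by \citet{CK}, who also proved APX-hardness. \citet{FGMS} obtained $1-\frac1e-\eps$ by solving the configuration LP and sampling one configuration per bin, independently. Their rounding applies to arbitrary downward-closed families of configurations, and they showed that $1-\frac1e$ is the limit in that generality. \citet{FV} proved that it is not the limit for knapsack constraints, by attaining $1-\frac1e+\delta$ for an absolute constant $\delta>0$, usually quoted as $10^{-180}$. On the negative side, \citet{CG} proved that it is NP-hard to beat the factor $\frac{10}{11}$. These are still the bounds reported in recent work, such as that of \citet{KK}. To our knowledge, even a $0.633$-approximation was not known before the present paper.

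\subsection{Results and techniques}

\paragraph{Approximation algorithm.} Our main result, proved in Sections~\ref{sec:alg} and~\ref{sec:patterns}, is the following.

\begin{theorem}\label{thm:main}
The maximum generalized assignment problem has a deterministic polynomial-time $0.64$-approximation.
\end{theorem}

Independent sampling loses a $\frac1e$-fraction of the LP value only when each item is spread thinly over many bins. We exploit this situation by letting a bin reserve a \emph{slot} for two items, charging it the larger of their weights. Each of the two items then receives half a request. Any selection of at most one item per slot is feasible, so half-requests can be rounded without loss by a bipartite matching. If all requests could be split in this way for free, a thinly-spread item would receive a $\mathrm{Poisson}(2)$ number of half-requests, and the ratio would rise from $1-\frac1e$ to $1-\frac{2}{e^2}\approx0.729$.

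The main difficulty is that splitting is not free. An item needs a lighter partner of similar value that lies outside its own configuration, and all of the natural candidates may belong to that same configuration. We show that, at each value scale, the items that may fail to find a partner fit into the bin together. Their total value is therefore bounded, so they can carry a substantial part of the LP value only when their marginals are large. In that case, independent sampling already does better than $1-\frac1e$.

\paragraph{Hardness of approximation.} Our second result, proved in Section~\ref{sec:hard}, narrows the gap from the other side.

\begin{theorem}\label{thm:hard}
For every $\eps>0$, it is NP-hard to approximate the maximum generalized assignment problem within factor $\frac{137}{153}+\eps$.
\end{theorem}

The reduction is a ternary version of the gadget of \citet{CG}, applied to a constraint satisfaction problem of \citet{Chan}. We do not determine the exact approximability threshold, which remains somewhere between $0.64$ and $\frac{137}{153}$.

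\subsection{Related knapsack extensions and rounding methods}

When weights and profits do not depend on the bin, we obtain the \emph{multiple knapsack} problem, which has a PTAS \citep{CK}. In \emph{generalized incremental knapsack}, a single capacity grows over time and profits depend on insertion times. For this problem, \citet{FSZ} gave a $(\frac12-\eps)$-approximation and a quasi-PTAS.

Several of our ingredients come from earlier work. Rounding through slots and bipartite matchings is due to \citet{ST}. Grouping items of consecutive weights, which we use for low-value items, appears there and in the linear grouping of \citet{FL}. \citet{AGTW} recently improved independent rounding for throughput maximization by viewing sampled configurations as slots and rematching jobs to them. The observation that only thinly-spread LP solutions are problematic is also used by \citet{FV}. Finally, our passage from an algorithm for all objective vectors to a single distribution follows \citet{CV}.

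\section{A Polynomial-Time $0.64$-Approximation}\label{sec:alg}

In this section, we present the algorithm and its analysis, apart from one statement about a single bin that is proved in Section~\ref{sec:patterns}.

A solution to the \emph{configuration LP} consists of a distribution $\mu_i$ over the configurations of each bin $i$, whose marginals $x_{ij}=\Pr_{S\sim\mu_i}[j\in S]$ satisfy $\sum_i x_{ij}\le1$ for every item $j$. Its value is $\sum_{i,j}p_{ij}x_{ij}$. This is a relaxation of our problem. For any fixed $\eps>0$, a rational solution within factor $1-\eps$ of the LP optimum, with explicitly listed supports, can be computed in deterministic polynomial time \citep{FGMS}. Taking $\eps=10^{-3}$, Theorem~\ref{thm:main} follows from the next result.

\begin{theorem}\label{thm:round}
Given a solution to the configuration LP, one can compute in deterministic polynomial time a feasible assignment with a profit of at least $0.641\cdot\sum_{i,j}p_{ij}x_{ij}$.
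\end{theorem}

\paragraph{Outline.} Section~\ref{subsec:pat} introduces patterns, which generalize configurations, and explains how to round them. Section~\ref{subsec:two} describes the two pattern distributions that we use. Section~\ref{subsec:item} analyzes their effect on a single item, and Section~\ref{subsec:final} completes the proof.

\subsection{Patterns and their rounding}\label{subsec:pat}

A \emph{slot} is a set of one or two items. Its \emph{size} in bin $i$ is the largest weight $w_{ij}$ of any of its members. A \emph{pattern} of bin $i$ is a family of pairwise disjoint slots whose total size is at most $W_i$. We identify configurations with patterns in which all slots are singletons.

Given a pattern $P$, the \emph{request} $y_j(P)$ for item $j$ is $1$ when $j$ forms a singleton slot, $\frac12$ when $j$ belongs to a two-item slot, and $0$ otherwise. For $t>0$, let $B_j(t)=\{i:p_{ij}\ge t\}$. The value of a choice of one pattern per bin is defined as
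\[
\val(P_1,\dots,P_m)=\sum_{j\in[n]}\int_0^\infty\min\Big\{1,\sum_{i\in B_j(t)}y_j(P_i)\Big\}\,dt .
\]

\begin{lemma}\label{lem:match}
Let $P_1,\dots,P_m$ be independent random patterns of the respective bins, with explicitly listed distributions. One can compute in deterministic polynomial time a feasible assignment with a profit of at least $\E[\val(P_1,\dots,P_m)]$.
\end{lemma}

\begin{proof}
Suppose first that the patterns are fixed. Form a bipartite graph between items and slots, in which each slot of $P_i$ is joined to each of its members $j$ by an edge of profit $p_{ij}$. Every matching is a feasible assignment, since an item weighs no more than the size of its slot.

For each item $j$, scan the bins by non-increasing $p_{ij}$ and keep the requests $y_j(P_i)$ until their total reaches $1$, truncating the last one if needed. The kept requests form a fractional matching. The amount that item $j$ keeps in the bins $B_j(t)$ is $\min\{1,\sum_{i\in B_j(t)}y_j(P_i)\}$, so the profit of this fractional matching is $\val(P_1,\dots,P_m)$. A maximum-profit matching is at least as good.

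For random patterns, note that independent variables $Y_i\in\{0,\frac12,1\}$ satisfy
\begin{equation}\label{eq:exact}
\E\Big[\Big(1-\sum_iY_i\Big)^+\Big]=\prod_i\Pr[Y_i=0]+\frac12\sum_i\Pr[Y_i=\tfrac12]\prod_{k\ne i}\Pr[Y_k=0],
\end{equation}
where $a^+=\max\{a,0\}$. Since $\min\{1,a\}=1-(1-a)^+$, and since $B_j(t)$ takes at most $m+1$ values, the expectation of $\val$ can be computed exactly in polynomial time. This remains true after some patterns have been fixed. We can therefore fix the patterns one at a time, without decreasing the conditional expectation.
\end{proof}

\subsection{Two distributions over patterns}\label{subsec:two}

Our first distribution for bin $i$ is $\mu_i$ itself. The second one favors two-item slots. To describe it, define the \emph{score} of item $j$ in a pattern $P$ by
\[
s_j(P)=\begin{cases}1&\text{if }y_j(P)=1,\\ 2/3&\text{if }y_j(P)=1/2,\\ 0&\text{if }y_j(P)=0.\end{cases}
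\]
Two half-requests thus score more than one full request. In addition, let
\[
f(x)=0.883\cdot\begin{cases}\frac43x-2x^2&\text{if }0\le x\le\frac1{12},\\[2pt] x+\frac1{72}&\text{if }\frac1{12}\le x\le1.\end{cases}
\]
This function is increasing and concave, with $f(0)=0$. The next lemma is the subject of Section~\ref{sec:patterns}.

\begin{lemma}\label{lem:dist}
For every bin $i$, one can compute in deterministic polynomial time a distribution $\nu_i$ over its patterns such that $\E_{P\sim\nu_i}[s_j(P)]\ge f(x_{ij})$ for every item $j$.
\end{lemma}

\subsection{The single-item inequality}\label{subsec:item}

Small marginals are served better by the distributions $\nu_i$, and large ones by the distributions $\mu_i$. We now show that one fixed combination of the two works for all marginals.

\begin{lemma}\label{lem:item}
Let $x_1,\dots,x_k\ge0$ have a sum of $X\le1$. Let $Y_1,\dots,Y_k\in\{0,\frac12,1\}$ be independent, with $\Pr[Y_i=1]+\frac23\Pr[Y_i=\frac12]\ge f(x_i)$ for every $i$. Then,
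\begin{equation}\label{eq:item}
\frac34\prod_i(1-x_i)+\frac14\,\E\Big[\Big(1-\sum_iY_i\Big)^+\Big]\le1-0.641X .
\end{equation}
\end{lemma}

\begin{proof}
When $X\le\frac14$, the left-hand side is at most
\[
\tfrac34e^{-X}+\tfrac14\le1-\tfrac34X(1-\tfrac X2)\le1-\tfrac{21}{32}X\le1-0.641X.
\]
We therefore assume that $X\ge\frac14$.

Decreasing the variables $Y_i$ can only increase the left-hand side. Hence, we may discard every index with $x_i=0$. Write $r_i=\Pr[Y_i=1]$ and $h_i=\Pr[Y_i=\frac12]$. By independently resetting $Y_i$ to zero with a suitable probability, we may also assume that $r_i+\frac23h_i$ equals $\sigma_i=\min\{f(x_i),\frac13\}$. Then $q_i=r_i+h_i$ satisfies $\sigma_i\le q_i\le\frac32\sigma_i\le\frac12$, and $\frac{h_i}{3}=q_i-\sigma_i$.

By~\eqref{eq:exact}, the expectation in~\eqref{eq:item} equals $(1+Z)\prod_i(1-q_i)$, where $Z=\sum_i\frac{h_i}{2(1-q_i)}$. Let $\kappa=\frac32e^{-1/3}$. Since $1+Z=\frac32(1+\frac23Z-\frac13)\le\kappa e^{2Z/3}$, this expectation is at most
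\[
\kappa\cdot\exp\Big(-\sum_i\Big(-\ln(1-q_i)-\frac{q_i-\sigma_i}{1-q_i}\Big)\Big).
\]
The derivative of the $i$-th summand with respect to $q_i$ is $-\frac{q_i-\sigma_i}{(1-q_i)^2}\le0$, so this summand is smallest at $q_i=\frac32\sigma_i$. Define
\[
g(q)=-\ln(1-q)-\frac{q}{3(1-q)}\qquad\text{and}\qquad b(x)=\frac1x\cdot g\Big(\frac32\min\Big\{f(x),\frac13\Big\}\Big).
\]
We have shown that $\E[(1-\sum_iY_i)^+]\le\kappa\exp(-\sum_ix_ib(x_i))$.

We now apply the AM-GM inequality, with weights $x_i/X$, to this bound and to $\prod_i(1-x_i)$. It follows that the left-hand side of~\eqref{eq:item} is at most $\sum_i\frac{x_i}{X}\Lambda(x_i,X)$, where
\[
\Lambda(x,X)=\frac34(1-x)^{X/x}+\frac\kappa4e^{-Xb(x)} .
\]
The following one-variable estimates are verified in Appendix~\ref{app:num}.

\begin{claim}\label{clm:num}
For every $x\in(0,1]$, we have $\Lambda(x,1)\le0.359$ and $\Lambda(x,\frac14)\le0.831$.
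\end{claim}

Thus, $\Lambda(x,X)\le1-0.641X$ for $X=\frac14$ and for $X=1$. Since $\Lambda$ is convex in $X$, the same holds for all $X\in[\frac14,1]$, which proves~\eqref{eq:item}.
\end{proof}

\subsection{The final algorithm}\label{subsec:final}

\paragraph{The algorithm.} We compute $\nu_1,\dots,\nu_m$ by Lemma~\ref{lem:dist}. We then apply Lemma~\ref{lem:match} twice, once to $\mu_1,\dots,\mu_m$ and once to $\nu_1,\dots,\nu_m$, and return the more profitable assignment.

\paragraph{Performance guarantee.} Let $V_\mu$ and $V_\nu$ be the expectations of $\val$ under the two product distributions, and let $P_i\sim\nu_i$ be independent. Our profit is at least
\begin{align*}
\frac34V_\mu+\frac14V_\nu
&=\sum_j\int_0^\infty\bigg(1-\frac34\prod_{i\in B_j(t)}(1-x_{ij})-\frac14\,\E\Big[\Big(1-\sum_{i\in B_j(t)}y_j(P_i)\Big)^+\Big]\bigg)dt\\
&\ge0.641\sum_j\int_0^\infty\sum_{i\in B_j(t)}x_{ij}\,dt\\
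&=0.641\sum_{i,j}p_{ij}x_{ij}.
\end{align*}
The inequality is Lemma~\ref{lem:item}, whose assumptions hold by Lemma~\ref{lem:dist} and by the constraint $\sum_ix_{ij}\le1$. This proves Theorem~\ref{thm:round}.

\section{Constructing High-Scoring Patterns}\label{sec:patterns}

In this section, we prove Lemma~\ref{lem:dist}. We fix a bin and omit its index, writing $W$, $w_j$, $\mu$ and $x_j$. Items with $w_j>W$ have $x_j=0$ and are ignored. For a vector $a$ and a set of items $S$, we write $a(S)=\sum_{j\in S}a_j$.

\subsection{Technical overview}

Let us give the items arbitrary \emph{values} $u_j\ge0$, unrelated to their profits, and call $\sum_ju_js_j(P)$ the \emph{$u$-score} of a pattern $P$. By duality, it will be enough to find, for every $u$, one pattern whose $u$-score is at least $\sum_ju_jf(x_j)$.

Suppose that each item of a configuration $S$ could share its slot with a different lighter item from outside $S$, of the same value. We would then obtain a pattern of $u$-score $\frac43u(S)$. The next lemma measures the shortfall from this ideal by a \emph{penalty} $\beta_j$ for each item. An item with $\beta_j=0$ contributes $\frac43u_j$, and an item with $\beta_j=1$ contributes $u_j$, as it does in a singleton slot. The same penalties work for all configurations.

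\begin{lemma}\label{lem:struct}
Let $u\ge0$, and let $H$ be the maximum $u$-score of a pattern. There exist penalties $\beta_j\in[0,1]$ such that:
\begin{enumerate}
\item Small total penalty: $\sum_ju_j\beta_j^2\le(8+\frac1{64})H$.
\item Exchange property: $\sum_{j\in S}\frac{4-\beta_j}{3}u_j\le(1+\frac1{48})H$ for every configuration $S$.
\end{enumerate}
\end{lemma}

To prove this lemma, we discard items of zero value. If no items remain, there is nothing to prove. Otherwise, we scale $u$ so that $H=1$. Since configurations are patterns,
\begin{equation}\label{eq:conf}
u(S)\le1\qquad\text{for every configuration }S,
\end{equation}
and in particular $u_j\le1$ for every item. We call item $j$ \emph{expensive} when $u_j>\frac1{64}$, and \emph{cheap} otherwise. These two classes are handled in Sections~\ref{subsec:exp} and~\ref{subsec:cheap}, and the distribution is constructed in Section~\ref{subsec:dist}.

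\subsection{Partners for expensive items}\label{subsec:exp}

\paragraph{The penalties.} Fix an order of the expensive items by non-decreasing weight. For $\theta>0$, let $N_\theta$ be the set of expensive items of value at least $\theta$, and let $I_\theta$ be the longest prefix of $N_\theta$ whose weight is at most $W$. The set $I_\theta$ is a configuration. It also has maximum cardinality among the configurations contained in $N_\theta$, so
\begin{equation}\label{eq:card}
|S\cap N_\theta|\le|I_\theta|\qquad\text{for every configuration }S.
\end{equation}

Consider an expensive item $j$. As $\theta$ increases within $(0,u_j]$, the prefix of $N_\theta$ that ends at $j$ can only lose items. Moreover, $N_\theta$ is constant on each of the left-open, right-closed intervals between consecutive item values. Hence, there is a number $\theta_j\in[0,u_j]$ such that
\begin{equation}\label{eq:theta}
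j\in N_\theta\setminus I_\theta\ \text{ for }0<\theta\le\theta_j,\qquad\text{and}\qquad j\in I_\theta\ \text{ for }\theta_j<\theta\le u_j.
\end{equation}
We set $\rho_j=\max\{\frac12,\frac{\theta_j}{u_j}\}$ and $\beta_j=2(1-\rho_j)$.

\begin{claim}\label{clm:pen}
$\sum_{j\text{ expensive}}u_j\beta_j^2\le7$.
\end{claim}

\begin{proof}
The function $\log_2(1/\rho)-4(1-\rho)^2$ vanishes at $\rho=\frac12$ and at $\rho=1$. It is concave in between, since its second derivative is $\frac1{\rho^2\ln2}-8<0$. Therefore,
\[
\beta_j^2\le\log_2\frac1{\rho_j}=\frac1{\ln2}\int_{\rho_ju_j}^{u_j}\frac{d\theta}\theta .
\]
Every $\theta\in(\rho_ju_j,u_j]$ lies in $(\frac1{128},1]$, and satisfies $j\in I_\theta$ by~\eqref{eq:theta}. Summing over $j$, and applying~\eqref{eq:conf} to the configuration $I_\theta$, we obtain
\[
\sum_{j\text{ expensive}}u_j\beta_j^2\le\frac1{\ln2}\int_{1/128}^1u(I_\theta)\,\frac{d\theta}\theta\le\log_2128=7 .\qedhere
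\]
\end{proof}

\begin{claim}\label{clm:exp}
Let $S$ be a configuration of expensive items. There is a pattern of expensive items with total size $w(S)$ and $u$-score at least $\sum_{j\in S}\frac{4-\beta_j}3u_j$.
\end{claim}

\begin{proof}
Each item of $S$ with $\beta_j=1$ forms a singleton slot, which contributes $u_j=\frac{4-\beta_j}3u_j$. The other items of $S$ have $\theta_j=\rho_ju_j>0$. We list them as $j_1,j_2,\dots$ by non-increasing $\theta_j$, and choose distinct partners for them in this order.

Consider the step for $j_\ell$, and let $\theta=\theta_{j_\ell}$. By~\eqref{eq:theta}, all of $j_1,\dots,j_\ell$ belong to $(S\cap N_\theta)\setminus I_\theta$. Together with~\eqref{eq:card}, this gives
\[
|I_\theta\setminus S|=|I_\theta|-|S\cap I_\theta|\ge|S\cap N_\theta|-|S\cap I_\theta|\ge\ell .
\]
Only $\ell-1$ partners have been chosen so far, so we can pick an unused partner from $I_\theta\setminus S$. Its value is at least $\theta$. Its weight is at most $w_{j_\ell}$, since $I_\theta$ is a prefix of $N_\theta$ and $j_\ell\in N_\theta\setminus I_\theta$.

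Each listed item $j$ now shares a slot with its partner. This slot has size $w_j$, and it contributes at least $\frac23(u_j+\theta_j)=\frac23(1+\rho_j)u_j=\frac{4-\beta_j}3u_j$. The slots are disjoint, as the partners are distinct and lie outside $S$.
\end{proof}

\subsection{Partners for cheap items}\label{subsec:cheap}

\paragraph{The penalties.} Order the cheap items by non-increasing density $u_j/w_j$. Let $F$ be the shortest prefix of weight at least $W$, or the set of all cheap items when no such prefix exists. We set $\beta_j=1$ for $j\in F$, and $\beta_j=0$ for all other cheap items. Removing the last item of $F$, if any, leaves a configuration. Hence, by~\eqref{eq:conf},
\begin{equation}\label{eq:cheap}
\sum_{j\text{ cheap}}u_j\beta_j^2=u(F)\le1+\frac1{64}.
\end{equation}

\begin{claim}\label{clm:cheap}
Let $S$ be a configuration of cheap items. There is a pattern of cheap items with total size at most $w(S)$ and $u$-score at least $\sum_{j\in S}\frac{4-\beta_j}3u_j-\frac1{48}$.
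\end{claim}

\begin{proof}
The items of $S\cap F$ form singleton slots. If $C=S\setminus F$ is empty, we are done. Otherwise, $F$ does not contain all cheap items, so $w(F)\ge W$ and
\[
w(F\setminus S)\ge W-w(S\cap F)\ge w(C).
\]
We build a set $D$ by adding items of $F\setminus S$ one at a time, stopping as soon as $w(D)\ge w(C)$. Every item of $D$ is at least as dense as every item of $C$, and therefore $u(D)\ge u(C)$.

List $C\cup D$ as $k_1,k_2,\dots$ by non-increasing weight. Without the last item added to $D$, this set weighs less than $2w(C)$. The same is then true without the heaviest item $k_1$. We discard $k_1$ and $k_2$, and form the slots $\{k_3,k_4\},\{k_5,k_6\},\dots$, of which the last may be a singleton. Their total size is
\[
w_{k_3}+w_{k_5}+\cdots\le\frac{w_{k_2}+w_{k_3}}2+\frac{w_{k_4}+w_{k_5}}2+\cdots\le w(C).
\]
They contribute at least $\frac23(u(C)+u(D)-\frac2{64})\ge\frac43u(C)-\frac1{48}$ to the $u$-score, and they are disjoint from $S\cap F$.
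\end{proof}

\paragraph{Concluding the proof of Lemma~\ref{lem:struct}.} Property~1 is the sum of Claim~\ref{clm:pen} and~\eqref{eq:cheap}. For property~2, we split a configuration $S$ into its expensive and cheap items, and apply Claims~\ref{clm:exp} and~\ref{clm:cheap} to the two parts. The resulting patterns use disjoint sets of items, and their sizes sum to at most $w(S)\le W$. Their union is therefore a pattern, with a $u$-score of at least $\sum_{j\in S}\frac{4-\beta_j}3u_j-\frac1{48}$. This score is at most $H=1$. \qed

\subsection{Proof of Lemma~\ref{lem:dist}: Computing the distribution}\label{subsec:dist}

\paragraph{One pattern for each value vector.} Let $u\ge0$, and take $H$ and $\beta$ from Lemma~\ref{lem:struct}. We average property~2 over $S\sim\mu$ and add $\frac1{72}$ times property~1, to obtain
\[
\sum_ju_j\Big(\frac43x_j-\frac{\beta_jx_j}3+\frac{\beta_j^2}{72}\Big)\le\Big(\frac{49}{48}+\frac{513}{4608}\Big)H=\frac{5217}{4608}H .
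\]
Over $\beta_j\in[0,1]$, the coefficient of $u_j$ is minimized at $\beta_j=\min\{12x_j,1\}$, where it equals $f(x_j)/0.883$. Consequently,
\begin{equation}\label{eq:dual}
\sum_ju_jf(x_j)\le0.883\cdot\frac{5217}{4608}H\le0.9998H .
\end{equation}
The maximum $u$-score can be approximated by a standard knapsack dynamic program, which is described in Appendix~\ref{app:fptas}.

\begin{claim}\label{clm:fptas}
Given a rational $u\ge0$, a pattern of $u$-score at least $0.9999H$ can be computed in polynomial time.
\end{claim}

By~\eqref{eq:dual}, the $u$-score of this pattern is at least $\sum_ju_jf(x_j)$.

\paragraph{One distribution for all items.} Consider the following linear system in the variables $u$:
\[
u\ge0,\qquad\sum_ju_j\big(s_j(P)-f(x_j)\big)\le-1\quad\text{for every pattern }P.
\]
We have just shown that a violated inequality can be found in polynomial time for every rational $u$. The ellipsoid method therefore produces, in polynomial time, a family $\mathcal P$ of patterns whose inequalities are already infeasible together with $u\ge0$ \citep[Chap.~6]{GLS}. By scaling, no $u\ge0$ satisfies $\sum_ju_j(s_j(P)-f(x_j))<0$ for all $P\in\mathcal P$. The minimax theorem then gives a distribution $\nu$ over $\mathcal P$ with $\E_{P\sim\nu}[s_j(P)]\ge f(x_j)$ for every $j$. We find it by solving a linear program of polynomial size. \qed

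\section{Hardness of Approximation}\label{sec:hard}

In this section, we prove Theorem~\ref{thm:hard}.

\subsection{Preliminaries}

Let $\mathcal T=\{(a,b,a+b,a-b):a,b\in\mathbb F_3\}$. This is a subgroup of $\mathbb F_3^4$ with nine elements, in which any two coordinates take each pair of values exactly once. An instance of Max-$\mathcal T$ has variables over $\mathbb F_3$ and constraints $c$ with non-negative weights $\omega_c$ that sum to $1$. Each constraint requires an ordered tuple of four distinct variables to lie in a specified coset of $\mathcal T$. We use the following special case of the theorem of \citet[Thm.~1.1]{Chan} on balanced pairwise independent subgroups.

\begin{theorem}[Chan]\label{thm:chan}
For every $\eps>0$, it is NP-hard to distinguish Max-$\mathcal T$ instances in which some labeling of the variables satisfies weight at least $1-\eps$ from those in which every labeling satisfies weight at most $\frac19+\eps$.
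\end{theorem}

We say that one tuple \emph{avoids} another when they differ in every coordinate.

\begin{claim}\label{clm:code}
Let $K$ be a coset of $\mathcal T$ and let $y\in\mathbb F_3^4$. The number of tuples in $K$ that avoid $y$ is $0$ when $y\in K$, and $2$ otherwise. Moreover, for any three fixed coordinates, at most three tuples in $K$ differ from $y$ in all of them.
\end{claim}

\begin{proof}
Exactly three tuples of $K$ agree with $y$ in a given coordinate, and exactly one agrees with it in two given coordinates. By inclusion-exclusion, at most $9-9+3=3$ tuples differ from $y$ in three fixed coordinates.

Similarly, the number of tuples that avoid $y$ is $9-12+6-t_3+t_4$, where $t_\ell$ counts the sets of $\ell$ coordinates on which $y$ agrees with some tuple of $K$. When $y\in K$, we have $t_3=4$ and $t_4=1$, so this number is $0$. Now suppose that $y\notin K$. Distinct tuples of $K$ are at Hamming distance at least $3$, so the nine balls of radius $1$ around them are disjoint. These balls have nine elements each, and therefore partition $\mathbb F_3^4$. It follows that $t_3=1$ and $t_4=0$, so the number is $2$.
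\end{proof}

\subsection{The reduction}

\paragraph{The construction.} Given a Max-$\mathcal T$ instance with $M$ constraints, let $d_z$ be the total weight of the constraints that contain the variable $z$, noting that $\sum_zd_z=4$.
\begin{itemize}
\item \emph{Bins}: For every variable $z$ and every $a\in\mathbb F_3$, there is a bin $(z,a)$ of capacity $9M$.
\item \emph{Blockers}: Every variable $z$ has two items of weight $9M$ and profit $d_z$, which are allowed in the three bins of $z$.
\item \emph{Tuple items}: Every constraint $c$ on $(z_1,\dots,z_4)$ has one item for each of its nine satisfying tuples $(a_1,\dots,a_4)$. This item has weight $1$ and profit $\omega_c$, and is allowed in the four bins $(z_\ell,a_\ell)$.
\end{itemize}
In any bin where it is not allowed, an item has weight $9M+1$.

\paragraph{Completeness.} Consider a labeling that satisfies weight at least $1-\eps$. For each variable, place its blockers in the two bins that disagree with its label. The remaining bin has room for all tuple items. By Claim~\ref{clm:code}, each of the nine items of a satisfied constraint is allowed in one of these remaining bins. The optimal profit is therefore at least $8+9(1-\eps)=17-9\eps$.

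\paragraph{Soundness.} Suppose that every labeling satisfies weight at most $\frac19+\eps$, and fix a feasible assignment. Let $O_z$ be the set of labels $a$ for which bin $(z,a)$ holds no blocker. This set is non-empty, and exactly $|O_z|-1$ blockers of $z$ are unassigned.

For a constraint $c$ on $(z_1,\dots,z_4)$, let $e_c=\sum_\ell(|O_{z_\ell}|-1)$, and let $m_c$ be the number of its satisfying tuples with $a_\ell\notin O_{z_\ell}$ for all $\ell$. The items of these tuples cannot be assigned. Hence, the total profit is at most $17-\sum_c\omega_c(e_c+m_c)$.

Now label each variable $z$ independently and uniformly from $O_z$, and let $\pi_c$ be the probability that $c$ is satisfied. We claim that $e_c+m_c\ge2(1-\pi_c)$. This is clear when $e_c\ge2$, and two cases remain:
\begin{itemize}
\item $e_c=0$: The labels of $c$ are determined. Either $\pi_c=1$, or $m_c=2$ by Claim~\ref{clm:code}.
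\item $e_c=1$: The labels of $c$ form one of two equally likely tuples, which agree in three coordinates. If one of them satisfies $c$, then $\pi_c\ge\frac12$ and the claim holds. Otherwise, each is avoided by two satisfying tuples. These all come from the at most three satisfying tuples that differ from them in the three common coordinates. Some satisfying tuple therefore avoids both, and $m_c\ge1$.
\end{itemize}
Since $\sum_c\omega_c\pi_c\le\frac19+\eps$, the profit is at most $17-2(\frac89-\eps)=\frac{137}9+2\eps$. The ratio between this bound and $17-9\eps$ tends to $\frac{137}{153}$ as $\eps\to0$, and Theorem~\ref{thm:hard} follows from Theorem~\ref{thm:chan}. \qed

\begin{thebibliography}{99}

\bibitem[Armbruster et~al.(2026)]{AGTW}
A.~Armbruster, F.~Grandoni, A.~Tinguely, and A.~Wiese.
Improved approximation algorithms for non-preemptive throughput maximization.
In \emph{STOC}, 2026. arXiv:2603.29451.

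\bibitem[Carr and Vempala(2002)]{CV}
R.~Carr and S.~Vempala.
Randomized metarounding.
\emph{Random Structures \& Algorithms}, 20(3):343--352, 2002.

\bibitem[Chakrabarty and Goel(2010)]{CG}
D.~Chakrabarty and G.~Goel.
On the approximability of budgeted allocations and improved lower bounds for submodular welfare maximization and GAP.
\emph{SIAM Journal on Computing}, 39(6):2189--2211, 2010. Preliminary version in FOCS 2008.

\bibitem[Chan(2016)]{Chan}
S.~O. Chan.
Approximation resistance from pairwise-independent subgroups.
\emph{Journal of the ACM}, 63(3), Article 27, 2016.

\bibitem[Chekuri and Khanna(2005)]{CK}
C.~Chekuri and S.~Khanna.
A polynomial time approximation scheme for the multiple knapsack problem.
\emph{SIAM Journal on Computing}, 35(3):713--728, 2005.

\bibitem[Faenza et~al.(2023)]{FSZ}
Y.~Faenza, D.~Segev, and L.~Zhang.
Approximation algorithms for the generalized incremental knapsack problem.
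\emph{Mathematical Programming}, 198:27--83, 2023. arXiv:2009.07248.

\bibitem[Feige and Vondr\'ak(2006)]{FV}
U.~Feige and J.~Vondr\'ak.
Approximation algorithms for allocation problems: Improving the factor of $1-1/e$.
In \emph{FOCS}, pages 667--676, 2006.

\bibitem[Fernandez de la Vega and Lueker(1981)]{FL}
W.~Fernandez de la Vega and G.~S. Lueker.
Bin packing can be solved within $1+\eps$ in linear time.
\emph{Combinatorica}, 1(4):349--355, 1981.

\bibitem[Fleischer et~al.(2006)]{FGMS}
L.~Fleischer, M.~X. Goemans, V.~S. Mirrokni, and M.~Sviridenko.
Tight approximation algorithms for maximum general assignment problems.
In \emph{SODA}, pages 611--620, 2006.

\bibitem[Gr\"otschel et~al.(1988)]{GLS}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem[Klimm and Knaack(2026)]{KK}
M.~Klimm and M.~Knaack.
Submodular welfare maximization with budget constraints in the random-order model.
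arXiv:2606.22520, 2026.

\bibitem[Shmoys and Tardos(1993)]{ST}
D.~B. Shmoys and \'E.~Tardos.
An approximation algorithm for the generalized assignment problem.
\emph{Mathematical Programming}, 62:461--474, 1993.

\end{thebibliography}

\appendix

\section{Additional Proofs from Section~\ref{sec:alg}}

\subsection{Proof of Claim~\ref{clm:num}}\label{app:num}

\paragraph{Bounds on $g$ and $b$.} Since $g(q)=\sum_{k\ge1}(\frac1k-\frac13)q^k$, the ratio
\[
\frac{g(q)-\frac23q}{q^2}=\frac16-\sum_{k\ge4}\Big(\frac13-\frac1k\Big)q^{k-2}
\]
is decreasing in $q$. We have $g(0.3)>0.2138$ and $g(\frac12)>0.359$. The ratio is therefore greater than $\frac4{27}$ at $q=0.3$, and positive at $q=\frac12$. Substituting $q=\frac32\sigma$ gives
\begin{equation}\label{eq:g}
g(\tfrac32\sigma)\ge\sigma+\tfrac13\sigma^2\ \text{ for }\sigma\le\tfrac15,\qquad\text{and}\qquad g(\tfrac32\sigma)\ge\sigma\ \text{ for }\sigma\le\tfrac13 .
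\end{equation}
As $f(x)\ge0.883x$, it follows that
\begin{equation}\label{eq:b}
b(x)\ge\min\{0.883,\ 0.359/x\}\qquad\text{for all }x\in(0,1].
\end{equation}
In addition, $f(\frac15)<\frac15$, so~\eqref{eq:g} implies that
\begin{equation}\label{eq:b2}
b(x)\ge\frac{f(x)}x+\frac{f(x)^2}{3x}\qquad\text{for }x\le\tfrac15 .
\end{equation}
Below, we also use that $\frac\kappa4<0.2687$, and that $(1-x)^{1/x}$ is decreasing and is at most $e^{-1-x/2}$.

\paragraph{The bound on $\Lambda(x,\frac14)$.} By~\eqref{eq:b}, we have $b(x)\ge0.35$. Hence,
\[
\Lambda(x,\tfrac14)\le\tfrac34e^{-1/4}+0.2687e^{-0.35/4}<0.831.
\]

\paragraph{The bound on $\Lambda(x,1)$ for $x\le\frac18$.} For all $x$, we have $f(x)\ge0.883(\frac43x-2x^2)$, since the linear piece of $f$ is tangent to this parabola. By concavity, $f(x)/x\ge8f(\frac18)>0.98$ in the current range. Inequality~\eqref{eq:b2} now gives
\[
b(x)\ge1.177-1.766x+\tfrac{0.98^2}{3}x\ge1.177-1.45x,
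\]
and therefore
\[
\Lambda(x,1)\le\tfrac34e^{-1-x/2}+0.2687e^{-1.177+1.45x}.
\]
The right-hand side is convex in $x$. It is less than $0.3588$ at $x=0$, and less than $0.3585$ at $x=\frac18$.

\paragraph{The bound on $\Lambda(x,1)$ for $x\ge\frac18$.} For $x\in[\frac18,\frac15]$, inequality~\eqref{eq:b2} and the AM-GM inequality give
\[
b(x)\ge0.883\Big(1+\frac1{72x}\Big)+\frac{0.883^2}3\Big(x+\frac1{36}\Big)\ge0.89+\frac{0.0122}x+0.259x>1 .
\]
For larger $x$, we use~\eqref{eq:b}. On each of the following intervals, we bound $(1-x)^{1/x}$ by its value at the left endpoint.
\[
\begin{array}{c|c|c|c}
\text{range of }x&(1-x)^{1/x}\le&b(x)\ge&\Lambda(x,1)\le\\\hline
{[1/8,\,1/5]}&0.3437&1&0.3567\\
{[1/5,\,1/3]}&0.3277&0.883&0.3570\\
{[1/3,\,1/2]}&0.2963&0.71&0.3544\\
{[1/2,\,2/3]}&0.25&0.53&0.3457\\
{[2/3,\,1]}&0.1925&0.35&0.3338
\end{array}
\]
In every case, $\Lambda(x,1)\le0.359$. \qed

\section{Additional Proofs from Section~\ref{sec:patterns}}

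\subsection{Proof of Claim~\ref{clm:fptas}}\label{app:fptas}

The $u$-score of a pattern depends only on which items are singletons and which are paired. For a given set of paired items, the total size is smallest when we sort them by non-increasing weight and pair them consecutively. Indeed, in any pairing, the $2\ell-1$ heaviest items occupy at least $\ell$ slots, so the size of the $\ell$-th largest slot is at least the $(2\ell-1)$-th largest weight. We may thus restrict attention to consecutive pairings.

Let $u_{\max}=\max_ju_j\le H$. If this value is zero, we return the empty pattern. Otherwise, we round the two possible contributions of each item, $u_j$ and $\frac23u_j$, down to multiples of $10^{-4}u_{\max}/n$. Every pattern loses at most $10^{-4}H$, and its rounded score takes one of $O(n^2)$ values.

We scan the items by non-increasing weight. A state records the current item, the rounded score so far, and whether a pair is currently open. For each state, we store the minimum total size. The current item $j$ can be treated in four ways:
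\begin{itemize}
\item It is skipped.
\item It becomes a singleton, which adds $w_j$ to the size.
\item It opens a pair, provided that none is open, which adds $w_j$ to the size.
\item It closes the open pair, which adds nothing to the size.
\end{itemize}
Among the final states with no open pair and with size at most $W$, we pick one of maximum rounded score and return its pattern. There are $O(n^3)$ states, and the pattern has a $u$-score of at least $0.9999H$. \qed

\end{document}
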